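\documentclass{amsart}
\usepackage{amssymb,amsthm,mathtools,enumerate}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\bS}{\mathbb S}
\newcommand{\LL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\trf}{\operatorname{trf}}
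\newcommand{\can}{\operatorname{can}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\infi}{\mathrm{inf}}

\title{The rational loop coproduct is a homotopy invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be an orientation-preserving homotopy equivalence of closed oriented manifolds with arbitrary fundamental group. We show that one nonzero integer annihilates the failure of $f$ to respect the Goresky--Hingston coproduct. In particular the coproduct and the string cobracket are homotopy invariants over $\Q$. The obstruction is the Dennis trace of the Whitehead torsion. We prove that it has finite order by combining the cyclotomic Frobenius with a sublinear bound on the equivariant dimension of spaces of loops of bounded length.
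\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The homology of the free loop space $\LL M$ of a closed oriented smooth manifold carries the Chas--Sullivan product \cite{CS} and the Goresky--Hingston coproduct \cite{GH}
\[
\Delta^{GH}\colon H_*(\LL M)\to H_{*+1-\dim M}(\LL M\times\LL M,\ M\times\LL M\cup\LL M\times M).
\]
The product is a homotopy invariant \cite{CKS}. So is the coproduct of simply connected manifolds in characteristic zero \cite{NW,RW}. In general the coproduct is not, as Naef found for the lens spaces $L(7,1)$ and $L(7,2)$ \cite{Naef}. Neither is the string cobracket \cite{Sum}.

Kenigsberg--Porcelli \cite{KP}, Naef--Safronov \cite{NSa} and Wahl \cite{Wahl} have each expressed the failure through an obstruction class. We use the version of \cite[Theorem A]{NSa}. Let $f\colon M'\to M$ be an orientation-preserving homotopy equivalence, and let $\pi=\pi_1M$. The Dennis trace of $\bS[\Omega M]$ induces a homomorphism $\tr\colon Wh(\pi)\to H_1(\LL M,M)$, which we apply to the Whitehead torsion $\tau(f)$. Then
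\begin{equation}\label{eq:defect}
\Delta^{GH}f_*x-(f\times f)_*\Delta^{GH}x=\pm\,\bar\nu'\otimes(\nu''\cdot f_*x)\pm(f_*x\cdot\nu')\otimes\bar\nu''.
\end{equation}
Here $\cdot$ is the loop product, and $\bar\nu'\otimes\nu''$ and $\nu'\otimes\bar\nu''$ are the images of $\nu=\tr\tau(f)$ under $\gamma\mapsto(\gamma^{-1},\gamma)$ and $\gamma\mapsto(\gamma,\gamma^{-1})$.

This formula does not say how large the failure can be. For lens spaces the class $\nu$ lies in a finite group. For a general manifold neither $Wh(\pi)$ nor $H_1(\LL M,M)$ is a torsion group. The purpose of this paper is to show that $\nu$ nevertheless always has finite order.

Our first step is geometric. Let $G$ be a finitely generated group and $\T$ the circle. In the cyclic bar construction, the loops in $BG$ of word length at most $r$ form a complex whose dimension grows linearly in $r$. We make the slope arbitrarily small without losing the circle action.

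\begin{theorem}[Proposition \ref{prop:choices}]\label{thm:A}
Let $\eps>0$. There are a model for $\LL BG$ and a $\T$-equivariant rational homology equivalence out of it, which sends the loops of length at most $r$ into nested $\T$-subspaces $X_r$ with the following property. For each finite subgroup $C_m\subset\T$, the integral homology of $X_r^{C_m}$ is finitely generated and vanishes above degree $\eps r+O_\eps(1)$.
\end{theorem}

The trace of a $K$-theory class is invariant under rotation and under the Frobenius maps. We show that these invariances hold to order $k$ on loops of length $O(k)$. Set against Theorem \ref{thm:A}, this leaves room only for constant loops. Write $Z(w)$ for the centraliser of $w\in G$.

\begin{theorem}[Theorem \ref{thm:rigid}]\label{thm:B}
For every group $G$ and every $n\ge0$, the image of the Dennis trace
\[
K_n(\Z G)\to HH_n(\Q G)=\bigoplus_{[w]}H_n(Z(w);\Q)
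\]
lies in the summand $w=1$.
\end{theorem}

Theorem \ref{thm:rigid} also determines the lift of the trace to negative cyclic homology. This refinement is what controls the contribution of $\pi_2$ in the next statement.

\begin{theorem}\label{thm:C}
For every connected finite complex $M$, the image of $\tr\colon Wh(\pi_1M)\to H_1(\LL M,M;\Z)$ is a torsion group.
\end{theorem}

Together with \eqref{eq:defect} this gives our main result.

\begin{theorem}\label{thm:main}
Let $f\colon M'\to M$ be an orientation-preserving homotopy equivalence of closed connected oriented smooth manifolds. There is an integer $m\ge1$ such that
\[
m\,\bigl(\Delta^{GH}f_*x-(f\times f)_*\Delta^{GH}x\bigr)=0\qquad\text{for all }x\in H_*(\LL M').
\]
The coproduct with coefficients in $\Q$, or in $\mathbb F_p$ for $p\nmid m$, is preserved by $f$.
\end{theorem}

\begin{corollary}\label{cor:cobracket}
The rational string cobracket is preserved by orientation-preserving homotopy equivalences of closed oriented manifolds.
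\end{corollary}

The examples of \cite{Naef,Sum} show that $m$ cannot always be $1$, and that the corollary fails integrally.

\begin{remark}
The case $n=0$ of Theorem \ref{thm:B} is the Bass trace conjecture for $\Z G$ \cite{Bass}. It was proved by OpenAI \cite{OAI1}, with an $\ell^1$ version in \cite{OAI2}. For groups satisfying the Farrell--Jones conjecture, Theorems \ref{thm:B} and \ref{thm:C} can be deduced from the rational description of $K_*(\Z G)$ in \cite{LR}. Our proof uses no assembly map and assumes nothing about $G$.
\end{remark}

\begin{remark}
The approach to traces through cyclic homology is due to Burghelea and Eckmann \cite{Bur,Eck}. The use of Frobenius goes back to Bass and Linnell \cite{Bass,Lin}, and in cyclotomic form to Berrick--Hesselholt \cite{BH}. We take from \cite{OAI1,OAI2} the idea that cyclic chains of linearly growing length should be too thin to carry a periodic class. Step loops, averaging in time and exponential weights all appear in \cite{OAI2}. Those papers work with complex coefficients, whereas the Frobenius argument needs integral information about fixed sets.

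Several tools in the proof of Theorem \ref{thm:A} are borrowed. They are the exponential smoothing of \cite{Gr82,BCG}, Maurey's random sampling \cite{Pis}, the mean shift iteration \cite{FH}, and the principles that dimension is bounded by entropy \cite{LW} and by volume contraction \cite{DO}.
\end{remark}

\subsection{Generalisations}
Kenigsberg and Porcelli conjecture that in families the obstruction is the Dennis trace of higher Whitehead torsion \cite[\S1.1]{KP}. If $M$ is aspherical, Theorem \ref{thm:B} shows that this trace is zero in $H_n(\LL M,M;\Q)$ for every $n$.

We do not determine the integer $m$ in Theorem \ref{thm:main}. In particular we do not prove the following, which the Farrell--Jones conjecture predicts.

\begin{conjecture}
Every prime dividing the order of $\tr\tau(f)$ is the order of an element of $\pi_1M$.
\end{conjecture}

\subsection{Structure of the paper}
Section \ref{sec:prelim} fixes models and notation. Section \ref{sec:tame} shows that traces grow linearly. Section \ref{sec:small} constructs invariant neighbourhoods of small dimension in Hilbert space, and Section \ref{sec:smooth} applies this to loops, proving Theorem \ref{thm:A}. Section \ref{sec:rigid} proves Theorem \ref{thm:B}. Section \ref{sec:proof} returns to manifolds.

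\section{Preliminaries}\label{sec:prelim}

\subsection{Loops}
Until Section \ref{sec:proof}, $G$ has a finite symmetric generating set with at most $D$ elements, where $D\ge2$. Let $d$ be the left invariant word metric. The constants implied by $\lesssim$ and $O(\cdot)$ depend only on $D$. We put $\T=\R/\Z$.

A \emph{step loop} is a pair $(w,\gamma)$, where $w\in G$ and $\gamma\colon\R\to G$ is a right continuous step function with $\gamma(t+1)=w\gamma(t)$. Its \emph{length} is the total distance jumped in one period. The group $G$ acts by $g(w,\gamma)=(gwg^{-1},g\gamma)$, and $\R$ acts by translation.

For fixed $w$, the step loops form the realisation of the simplicial set $EG$. The quotient $Y$ of the space of all step loops by $G$ is the cyclic bar construction, a model for the $\T$-space $\LL BG$. Let $Y_r\subset Y$ consist of the loops of length at most $r$. The point $Y_0$ is the basepoint. The power maps
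\[
P_m(w,\gamma)=(w^m,\gamma(m\,\cdot)),\qquad P_m\colon Y_r\to Y_{mr}^{C_m},
\]
are equivariant along the isomorphism $\T\cong\T/C_m$.

We also use the telescope $Y'_r$. It consists of the classes of triples $(w,\gamma,\rho)$ with $1\le\rho\le r$ and $\gamma$ of length at most $\rho$, with $Y_0\times[1,r]$ collapsed. Let $P_m$ multiply $\rho$ by $m$. The projection $Y'_r\to Y_r$ is a $\T$-homotopy equivalence, commuting with inclusions and with $P_m$.

\subsection{Circle actions}
For a $\T$-space $X$, let $\Z[X]$ be its chain complex, viewed as a spectrum with $\T$-action. It is reduced when $X$ contains the basepoint. Equivariant maps of spectra are meant in the Borel sense, and $[-,-]^\T$ denotes their homotopy classes. Put
\[
HC^-_n(X)=\pi_n\Z[X]^{h\T},\qquad HP_n(X)=\pi_n\Z[X]^{t\T}.
\]
These are modules over $H^*(B\T)=\Z[t]$. Writing $H^\T_*$ for Borel homology, we have a long exact sequence
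\[
HP_{n+1}(X)\to H^\T_{n-1}(X)\xrightarrow{\trf}HC^-_n(X)\xrightarrow{\can}HP_n(X).
\]
If $H_j(X)=0$ for $j>q$, then $H^\T_j(X)\cong HP_j(X)$ for $j\ge q$. The \emph{$k$-th truncation} of a class in $HC^-_n(X)$ is its restriction to $S^n\wedge S(\C^k)_+$, that is, its reduction modulo $t^k$.

By \cite[Lemma II.4.2]{NSc}, $(\Z[X]^{tC_p})^{h(\T/C_p)}$ is the $p$-completion of $\Z[X]^{t\T}$. The generator of $H^2(B(\T/C_p))$ acts on it as $pt$. We write $X\langle m\rangle$ for $X$ with $\T$ acting through the $m$-th power map.

\begin{definition}
A $\T$-space $X$ is \emph{$q$-small} if, for every $m\ge1$, it is $C_m$-equivariantly dominated by a finite $C_m$-complex and $H_j(X^{C_m};\Z)=0$ for $j>q$.
\end{definition}

\begin{lemma}\label{lem:loc}
Let $X$ be $q$-small and $p$ a prime.
\begin{enumerate}[(i)]
\item The map $\Z[X^{C_p}]^{tC_p}\to\Z[X]^{tC_p}$ is an equivalence.
\item The groups $HP_n(X\langle p^i\rangle,X^{C_p}\langle p^i\rangle)$ are finitely generated, and their localisations at $p$ are killed by $p^{i(q+2)}$.
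\item Localised at $p$, the cokernel of $HP_n(X^{C_{p^l}})\to HP_n(X)$ is killed by $p^{l^2(q+2)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds for finite $C_p$-complexes and passes to retracts.

The groups in (ii) are finitely generated because the total homology of the pair is. For $i=0$ their $p$-completions vanish by (i). Hence $H^\T_j(X,X^{C_p};\Z_{(p)})=0$ for $j\ge q+1$. The Borel construction of $X\langle p^i\rangle$ fibres over that of $X$ with fibre $BC_{p^i}$. In each high total degree, the $p$-local relative Serre spectral sequence has at most $q+2$ nonzero terms, each killed by $p^i$. This proves (ii).

For (iii), apply (ii) for each $i<l$ to the $q$-small $\T/C_{p^i}$-space $X^{C_{p^i}}$.
\end{proof}

\section{Tame classes}\label{sec:tame}

\subsection{Definition and first properties}
Give $\Sigma^\infty Y_r$ the Frobenius maps
\[
\varphi_p\colon\Sigma^\infty Y_r\xrightarrow{P_p}(\Sigma^\infty Y_{pr})^{hC_p}\to(\Sigma^\infty Y_{pr})^{tC_p}.
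\]
Give the sphere spectrum $S^n$ the trivial action and its usual Frobenius maps, which factor through $(S^n)^{hC_p}$.

\begin{definition}\label{def:tame}
A \emph{tame class} of degree $n\ge0$ consists of:
\begin{itemize}
\item a sequence $E_1\to E_2\to\cdots$ of spectra with $\T$-action, with equivariant maps $\varphi_p\colon E_r\to E_{pr}^{tC_p}$ for all primes $p$;
\item equivariant maps of sequences $\partial\colon E_r\to S^n$ and $\psi\colon E_r\to\Sigma^\infty Y_r$, commuting with the $\varphi_p$;
\item an integer $\ell\ge1$ such that the fibre of $\partial\colon E_r\to S^n$ is $(n+2k(r)-1)$-connective, where $k(r)=\lfloor r/2\ell\rfloor$.
\end{itemize}
In the colimit $\partial$ is an equivalence, and $\psi\partial^{-1}$ defines the \emph{underlying class} $x\in HC^-_n(Y)$.
\end{definition}

\begin{lemma}\label{lem:tame}
Fix a tame class and an integer $r$, and put $k=k(r)$.
\begin{enumerate}[(i)]
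\item The projection $S^n\wedge S(\C^k)_+\to S^n$ lifts equivariantly to $E_r$.
\item If $A$ is a spectrum with $\T$-action and $\pi_jA=0$ for $j>2k-2$, then $\partial^*\colon\pi_nA^{h\T}\to[E_r,A]^\T$ is bijective.
\item Let $X$ have finitely generated total homology, and let $\eta\in HC^-_n(X)$. Suppose that
\[
E_r\xrightarrow{\partial}S^n\xrightarrow{\eta}\Z[X]^{hC_p}\to\Z[X]^{tC_p}
\]
is $\T/C_p$-equivariantly null. Then $\can\eta$ is divisible by $p^k$ in $HP_n(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sphere $S(\C^k)$ has free cells $\T\times D^{2i}$ with $i<k$. So the obstructions in (i) lie below the connectivity of the fibre of $\partial$. In (ii), the spectrum of equivariant maps from that fibre to $A$ has homotopy only in negative degrees.

In (iii), part (i) shows that $S^n\to\Z[X]^{tC_p}$ is null on $S^n\wedge S(\C^k)_+$. It is therefore divisible by the Euler class of $\C^k$ as a representation of $\T/C_p$. This class is $(pt)^k$. So $\can\eta$ is divisible by $p^k$ in the $p$-completion of the finitely generated group $HP_n(X)$, and hence in the group itself.
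\end{proof}

\subsection{Traces are tame}
A filtered spectrum is a sequence $A_r\to A_{r+1}$ indexed by $\Z$, with colimit $A_\infty$. Let $\bS(r)$ be the sphere placed in filtrations $\ge r$. For a filtered $\mathbb E_1$-ring $R$, the spectrum $\THH(R)$ is filtered and has natural equivariant maps $\THH(R)_r\to\THH(R)_{pr}^{tC_p}$. These induce the usual Frobenius on the colimit; see \cite[Appendix A]{AMMN} and \cite[Appendix C]{HW}.

For the filtered group ring $A=\bigoplus_{g}\bS(d(1,g))$ we have $\THH(A)_r=\Sigma^\infty_+Y_r$. Its Frobenius is induced by $P_p$, as in \cite[Lemma IV.3.1]{NSc}.

\begin{proposition}\label{prop:tame}
For $y\in K_n(\bS[G])$, the image of $y$ under the trace
\[
K_n(\bS[G])\to\pi_n\THH(\bS[G])^{h\T}\to HC^-_n(Y)
\]
underlies a tame class.
\end{proposition}

\begin{proof}
By \cite{RSW} there is a small stable $\infty$-category $\Lambda$ whose localising motive is the $(1-n)$-fold suspension of the unit. For $n=1$, take finite spectra. Then $\THH(\Lambda)\simeq S^{1-n}$ as a cyclotomic spectrum. Moreover $y$ is an element of $K_1(\mathcal C_\infty)$, where $\mathcal C_\infty=\Lambda\otimes\mathrm{Perf}(\bS[G])$.

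Let $\mathcal C=\Lambda\otimes\mathrm{Perf}(A)$, formed with filtered modules. The colimit functor $\mathcal C\to\mathcal C_\infty$ is a Verdier quotient up to idempotent completion. Represent the boundary of $y$ in $K_0$ of its kernel by an object $\Pi$. Let $R$ be the filtered endomorphism ring of $\Pi$, so that $R_\infty=0$.

The object $\Pi$ lies in the thick subcategory generated by the filtration shifts of $L\otimes A$, for some $L\in\Lambda$. Consider the ring map
\[
R\times(\End(L)\otimes A)\to\End(\Pi\oplus L\otimes A).
\]
On $\THH$ its second summand is an equivalence, by Morita invariance. We obtain a map
\begin{equation}\label{eq:morita}
\THH(R)\to\THH(\Lambda)\otimes\THH(A)
\end{equation}
that respects filtrations, actions and Frobenius maps.

The trace on $K(\mathcal C)$ takes values in filtration $0$, and $\THH(A)_0=\Sigma^\infty_+Y_0$. So the trace of $y$ in $\THH(\Lambda)\otimes\Sigma^\infty Y$ depends only on the image of $y$ in the cofibre of $K(\mathcal C)\to K(\mathcal C_\infty)$, which is $[\Pi]$. The trace of an object is the image of the unit of its endomorphism ring. Hence the trace of $y$ is the image under \eqref{e q:dummy}\hspace{-0pt}of the following class: the unit $\bS\to\THH(R)_0$, together with its unique nullhomotopy in $\THH(R)_\infty=0$.

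Since $R_\infty=0$, the unit becomes null in $R_\ell$ for some $\ell\ge1$. Let $Q$ be the filtered $\mathbb E_1$-ring freely generated by a nullhomotopy of the unit in filtration $\ell$. Then there is a ring map $Q\to R$. We have $Q_\infty=0$, and the associated graded of $Q$ is free on one class of degree $1$ and weight $\ell$.

It follows that $\THH(Q)_0=\bS$ and $\THH(Q)_\infty=0$. The associated graded of $\THH(Q)$ lives in weights $j\ell$, and is $j$-connective in weight $j\ell$. Thus $\THH(Q)_\infty/\THH(Q)_r$ is $(\lfloor r/\ell\rfloor+1)$-connective, and $\THH(Q)_r$ is $\lfloor r/\ell\rfloor$-connective.

Put $E_r=\Sigma^{n-1}(\THH(Q)_r/\THH(Q)_0)$. Let $\partial$ be the boundary map, whose fibre is $\Sigma^{n-1}\THH(Q)_r$. Let $\psi$ be induced by $Q\to R$ and \eqref{eq:morita}. This is the required tame class.
\end{proof}

\section{Small neighbourhoods}\label{sec:small}

\subsection{Preamble}
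For $w\in G$, let $H_w$ be the real Hilbert space of locally square integrable maps $f\colon\R\to\ell^2(G)$ with $f(t+1)=wf(t)$. Its norm is given by $\|f\|^2=\int_0^1|f(t)|^2dt$. Put
\[
\cH=\coprod_w(H_w\setminus0).
\]
The formulas for step loops define power maps $P_m$ and an isometric action of $G\times\R$ on $\cH$. So $\cH/G$ is a $\T$-space.

The $Z(w)$-module $H_w$ is a multiple of the regular representation. Its matrix coefficients therefore tend to zero at infinity, uniformly on compact sets. In particular $G$ acts properly on $\cH$. We write $X^\infi$ and $X^\fin$ for the parts of $X\subset\cH/G$, or of $Y$, on which $w$ has infinite and finite order.

\begin{definition}
A \emph{well} is a function $u$ on $\cH$ that equals $\|f-z_u\|^2+b_u$ on one $H_w$ and $+\infty$ elsewhere. We require that its \emph{centre} $z_u$ has norm at least $\frac12$ and that its \emph{floor} $b_u$ is positive. A \emph{net} is a measure on the set of wells of the form
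\[
\mu=\sum_{u}\sum_{g\in G}\int_0^1\delta_{(g,t)u}\,dt,
\]
where $u$ runs over finitely many wells.
\end{definition}

Nets are $G\times\R$-invariant, since translation by $1$ acts on $H_w$ as $w$.

\begin{proposition}\label{prop:small}
Let $0<b\le s<s'\le\frac1{200}$. Let $\mu_1,\mu_2,\dots$ be nets of wells with floors at least $b$. Let $1\le h_1\le h_2\le\cdots$ satisfy
\[
\mu_i\{u:u(f)<\tfrac1{100}\}\le e^{h_i}\qquad\text{for all }f\in\cH.
\]
Then there are $G\times\R$-invariant open sets $\cO_1\subset\cO_2\subset\cdots\subset\cH$ such that:
\begin{enumerate}[(i)]
\item if $\mu_i\{u:u(f)<s\}\ge e^{-h_i}$, then $f\in\cO_i$;
\item if $f\in\cO_i$, then $u(f)<s'$ for some well $u$ of $\mu_1,\dots,\mu_i$;
\item $\cO_i/G$ is $q_i$-small, with $q_i\lesssim(h_i+i)/\log(s'/s)+\log(1/b)$;
\item for each $i$, the space $(\cO_i/G)^\infi$ has $C_p$-fixed points for only finitely many primes $p$.
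\end{enumerate}
\end{proposition}

The proof occupies the rest of this section. The sets $\cO_i$ will be superlevel sets of a truncated Riesz potential.

\subsection{The potential}
Put $\delta=\frac1{100}$. For $a\ge1$ let $\Phi_a(u)=u^{-a}e^{-1/(\delta-u)}$ on $(0,\delta)$, and let $\Phi_a=0$ on $[\delta,\infty)$. With $L=a/u+(\delta-u)^{-2}$ we have
\[
\Phi_a'=-L\Phi_a,\qquad\Phi_a''=\bigl(L^2+a/u^2-2(\delta-u)^{-3}\bigr)\Phi_a.
\]
So $\Phi_a$ is smooth, nonincreasing and convex, and $\Phi_a\le|\Phi_a'|$. Moreover
\begin{equation}\label{eq:kernel}
\begin{aligned}
u\Phi_a''(u)&\le(a+601)|\Phi_a'(u)|&&\text{for }u\le2\delta/3,\\
u\Phi_a''(u)&\lesssim a^2(2\delta/3)^{-a}\lesssim\Phi_a(\delta/2)\le\Phi_a(s')&&\text{for }u\ge2\delta/3.
\end{aligned}
\end{equation}
Define
\[
a_j=1+\frac{2h_j+j+2}{\log(s'/s)},\qquad c_j=2^je^{h_j}\Phi_{a_j}(s'),\qquad\Psi_i(f)=\sum_{j\le i}\frac1{c_j}\int\Phi_{a_j}(u(f))\,d\mu_j(u).
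\]
Under the hypothesis of (i), $\Psi_i(f)\ge2^{-i}e^{-2h_i}(s'/s)^{a_i}>2$. If the conclusion of (ii) fails, then $\Psi_i(f)\le\sum_{j\le i}2^{-j}<1$. So for any $\beta\in[1,2]$, the sets $\cO_i=\{\Psi_i>\beta\}$ are nested and satisfy (i) and (ii). We choose $\beta$ below.

Fix $i$ and omit it from the notation. Write $\int$ for $\sum_{j\le i}c_j^{-1}\int d\mu_j$, with $\Phi$ standing for $\Phi_{a_j}(u(f))$ in the $j$-th term.

The centres of the wells form the $G$-orbit of a compact set. Those that contribute on a ball of radius $\frac1{10}$ are within $\frac25$ of one another, so their inner products exceed $\frac16$. By the decay of matrix coefficients, a single element of $G$ moves them all into a fixed compact set. Hence $\Psi$ is smooth.

\subsection{The mean shift}
Where $\Psi>0$, define
\[
\Omega(f)=\int|\Phi'|,\qquad Tf=\frac1{\Omega(f)}\int|\Phi'|\,z_u.
\]
The map $T$ is smooth and equivariant. Its image lies in the $G$-orbit of a compact set, because the closed convex hull of a compact set is compact. We have $\nabla\Psi=2\Omega\,(Tf-f)$. Convexity of $\Phi_a$ gives
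\begin{equation}\label{eq:shift}
\Psi(f')\ge\Psi(f)+\Omega(f)\bigl(\|f-Tf\|^2-\|f'-Tf\|^2\bigr).
\end{equation}
So $T$ preserves $\cO$, and straight lines give an equivariant homotopy in $\cO$ from the identity to $T$.

\begin{lemma}\label{lem:volume}
There is $q\lesssim a_i+\log(1/b)$ such that, wherever $\Psi\ge1$, the derivative $dT$ is compact and $\|\Lambda^jdT\|\le\frac12$ for all $j>q$.
\end{lemma}

\begin{proof}
Differentiation gives
\[
dT(e)=\frac2\Omega\int\Phi''\langle z_u-f,e\rangle(z_u-f)+\frac2\Omega\Bigl(\int\Phi''\langle z_u-f,e\rangle\Bigr)(f-Tf).
\]
We have $\Omega\ge\Psi\ge1$. By \eqref{eq:kernel} and the choice of $c_j$,
\[
2\int u\Phi''\le2(a_i+601)\Omega+O(1)\sum_j2^{-j}\le a\,\Omega
\]
for some $a\lesssim a_i$. The first term of $dT$ is therefore a positive operator of trace at most $a$. The second has rank at most one, and norm at most $a/\sqrt b$ because $\|z_u-f\|\le u(f)/\sqrt b$.

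So the first singular value of $dT$ is at most $2a/\sqrt b$, and the $(j+1)$-st is at most $a/j$. Hence $\|\Lambda^jdT\|\le2a^j/(\sqrt b\,(j-1)!)$, and the lemma follows.
\end{proof}

At a critical point with $\Psi\ge1$, the Hessian $2\Omega(dT-1)$ is Fredholm. By the implicit function theorem, the values of $\Psi$ at nearby critical points are critical values of a smooth function of finitely many variables. By Sard's theorem and separability, we may choose $\beta$ to be a regular value of every $\Psi_i$.

The closure of $T(\cO)$ is compact modulo $G$ and lies in $\{\Psi\ge\beta\}$. By \eqref{eq:shift} and regularity, its image $A$ under $T$ lies in $\cO$. Thus
\begin{equation}\label{eq:compact}
T^2(\cO)\subset A\subset\cO,\qquad\text{with $A$ invariant and $A/G$ compact.}
\end{equation}

\subsection{Proof of (iii) and (iv)}
Fix $m\ge1$. Choose $\zeta>0$ such that the $10\zeta$-neighbourhood of $A$ lies in $\cO$. Choose a $\zeta$-dense subset $\Sigma\subset A$ that is invariant under $G\times\frac1m\Z$ and consists of finitely many $G$-orbits. Let $\mathcal K$ be the simplicial complex of subsets of $\Sigma$ of diameter less than $4\zeta$. If $\zeta$ is small, properness shows that a subdivision of $\mathcal K/G$ is a finite $C_m$-complex.

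Let $\iota\colon\mathcal K\to\cO$ be the affine extension of the inclusion of $\Sigma$. Let $\varpi\colon A\to\mathcal K$ have barycentric coordinates proportional to $(2\zeta-\|f-z\|)_+$, for $z\in\Sigma$. Both maps are equivariant and Lipschitz on the quotients. Straight lines show that $\iota\varpi T^2$ is equivariantly homotopic to the identity of $\cO$. So $\mathcal K/G$ dominates $\cO/G$.

We use the Federer--Fleming deformation in the following form \cite{FF}, \cite[\S3.1]{Gr83}. For a finite simplicial complex $L$, every Lipschitz map from a finite $j$-complex to $L$ of sufficiently small $j$-volume is homotopic to a map into the $(j-1)$-skeleton.

Take $L=(\mathcal K/G)^{C_m}$ and $j>q$. By Lemma \ref{lem:volume}, the $j$-volume of $\varpi T^N\iota$ on the $j$-skeleton of $L$ tends to zero as $N\to\infty$. So this map is zero on $H_j(L)$ for large $N$. The identity of $H_j((\cO/G)^{C_m})$ is induced by $\iota\circ(\varpi T^N\iota)\circ\varpi T^2$, and therefore vanishes. This proves (iii).

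Suppose that (iv) fails. By \eqref{eq:compact}, the compact space $(A/G)^\infi$ has $C_p$-fixed points for infinitely many $p$. A limit point of these is fixed by $\T$. Since $G$-orbits are discrete, it is represented by a constant function $f\in H_w$. Its value is a nonzero vector of $\ell^2(G)$ fixed by $w$, which is impossible when $w$ has infinite order. \qed

\section{Smoothing loops}\label{sec:smooth}

\subsection{The smoothing map}
Fix an integer $\kappa\ge1$, to be chosen large. For a step function $\gamma\colon\R\to G$, let $F_\gamma(\tau)\in\ell^2(G)$ be the unit vector proportional to
\[
x\mapsto D^{-\Delta_\gamma(\tau,x)},\qquad\Delta_\gamma(\tau,x)=\frac1{2\kappa}\int_{\tau-\kappa}^{\tau+\kappa}d(\gamma(\sigma),x)\,d\sigma.
\]
Suppose that $\gamma$ jumps a total distance $\nu$ on $[\tau-\kappa,\tau+\kappa]$. Then $F_\gamma(\tau)(x)\le D^{2\nu-d(\gamma(\tau),x)}$. A sphere of radius $R$ has at most $D^R$ elements. Hence
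\begin{equation}\label{eq:tight}
F_\gamma(\tau)\text{ has norm at most }10^{-3}\text{ outside the ball }B(\gamma(\tau),4\nu+20).
\end{equation}
Also $|\partial_\tau F_\gamma|\le\nu\log D$ almost everywhere.

Define
\[
F(w,\gamma,\rho)=\bigl(t\mapsto F_{\gamma(\cdot/\rho)}(\rho t)\bigr)\in H_w.
\]
This is continuous and equivariant, and it commutes with each $P_m$. It induces a map $F\colon Y'_\infty\to\cH/G$, and we base $\cH/G$ at the image of the basepoint.

The group $Z(w)$ acts properly on the contractible space $H_w\setminus0$. Covering by small balls shows that the quotient has rational homology $H_*(Z(w);\Q)$. So $F$ is a rational homology equivalence.

\subsection{Patterns}
We approximate smoothed loops by a discrete family.

A \emph{dyadic path} is a locally finite partition of $\R$ into intervals $[j2^{-i},(j+1)2^{-i})$ with $i\ge0$, together with a function $\gamma\colon\R\to G$ that is constant on each of them. Its \emph{complexity} is the measure $\chi_\gamma$ that gives each endpoint the mass $1$ plus the distance jumped there. Put $V_\gamma(\tau)=\chi_\gamma([\tau-3\kappa,\tau+3\kappa])/\kappa$, which is at least $1$.

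A \emph{segment} $y$ is a dyadic path $\gamma$ with a compact interval $J$ of positive length. We write $y(\sigma)$, for $\sigma\in[0,1]$, for the affine reparametrisation of $F_\gamma|_J$. Let $V(y)$ be the average of $V_\gamma$ over $J$, and put
\[
N(y)=V(y)\max(|J|,\kappa),\qquad R(y)=5N(y)+20,\qquad x_y=\gamma(\min J).
\]
Each point of $J+[-2\kappa,2\kappa]$ is within $3\kappa$ of all points in a subset of $J$ of measure $\min(|J|,\kappa)$. Therefore
\begin{equation}\label{eq:complexity}
\chi_\gamma(J+[-2\kappa,2\kappa])\le N(y).
\end{equation}
By \eqref{eq:tight}, each $y(\sigma)$ has norm at most $10^{-3}$ outside $B(x_y,R(y))$. Consequently, for $g\in G$,
\begin{equation}\label{eq:displace}
|gy(\sigma)-y(\sigma')|\le1\quad\Longrightarrow\quad d(x_y,gx_y)\le2R(y).
\end{equation}

\begin{definition}
An \emph{$m$-pattern} is a tuple $c=(w,v,t_0,y)$, where $t_0\in\R$, $y$ is a segment, and $w,v\in G$ are such that $v$ and $v^{-m}w$ move $x_y$ by at most $2R(y)$. The \emph{deviation} of $f\in H_w$ from $c$ is
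\[
\dev_c(f)=\frac1m\sum_{j=0}^{m-1}\int_0^1\Bigl|f\Bigl(t_0+\frac{j+2\sigma}m\Bigr)-v^jy(\sigma)\Bigr|^2d\sigma.
\]
\end{definition}

Each time modulo $1$ occurs twice in this sum. So $\dev_c(f)=\frac12\|f-z_0\|^2+\frac12\|f-z_1\|^2$, where the unit vectors $z_0,z_1\in H_w$ are assembled from translates of the two halves of $y$. We discard the patterns with $\dev_c\ge\frac1{100}$ everywhere. For the others $\|z_0-z_1\|<\frac15$, so $\dev_c+b$ is a well for every $b>0$.

\begin{lemma}\label{lem:pattern}
Let $f\in H_w$ satisfy $f(t+\frac1m)=vf(t)$. Let $y$ be a segment with
\[
\int_0^1|f(t_0+2\sigma/m)-y(\sigma)|^2d\sigma<\tfrac1{100}.
\]
Then $c=(w,v,t_0,y)$ is an $m$-pattern, and $\dev_c(f)$ equals this integral. Every $g\in G$ with $gf(t)=f(t)$ for all $t$ moves $x_y$ by at most $2R(y)$.
\end{lemma}

\begin{proof}
By the triangle inequality, $|vy(\sigma)-y(\sigma+\frac12)|\le1$ for some $\sigma\le\frac12$. Likewise $|gy(\sigma)-y(\sigma)|\le1$ for some $\sigma$. Apply \eqref{eq:displace}, noting that $g=v^{-m}w$ is allowed. All $m$ terms of $\dev_c(f)$ are equal.
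\end{proof}

The next two lemmas contain the key point. The rounding error tends to zero as $\kappa$ grows, while the entropy per unit length does not depend on $\kappa$.

\begin{lemma}\label{lem:round}
Let $\kappa$ be large, and let $(w,\gamma)$ be a step loop of length at most $\rho$. There is a $1$-pattern $c$ with $|J|=2\rho$, $V(y)\le40$ and $\dev_c(F(w,\gamma,\rho))\lesssim1/\kappa$.
\end{lemma}

\begin{proof}
Rescale $\gamma$ to have period $\rho$, and put $J=[0,2\rho]$. Let $\nu$ be the measure recording the distances jumped by $\gamma$. For any interval $I$, the average of $\nu(I+\tau)$ over $\tau\in J$ is at most $|I|$.

Start from the unit intervals, and repeatedly bisect any interval $I$ with $|I|\nu(I)>1$. Inside a unit interval $I_0$, at most $2^{-i}\nu(I_0)$ intervals of length $2^{-i}$ are bisected. So $I_0$ is cut into at most $1+2\nu(I_0)$ pieces.

In each piece $I$ choose an independent uniform random time $\tau_I$. Let $\hat\gamma$ equal $\gamma(\tau_I)$ on $I$, and put $y=(\hat\gamma,J)$. A jump of $\hat\gamma$ is at most the $\nu$-measure of the interval between two consecutive chosen times. So for every choice,
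\[
\kappa V_{\hat\gamma}(\tau)\le6\kappa+1+3\nu([\tau-3\kappa-2,\tau+3\kappa+1]),
\]
and hence $V(y)\le40$.

Fix $\tau$, and let $l=l(\tau)\ge2\kappa$ be the number of pieces meeting $[\tau-\kappa,\tau+\kappa]$. For each $x$, the error $\mathcal E(x)=\Delta_{\hat\gamma}(\tau,x)-\Delta_\gamma(\tau,x)$ is a sum of $l$ independent terms. Each has absolute value at most $|I|\nu(I)/2\kappa\le1/2\kappa$, and all but two have mean zero. Thus $|\mathbb E\,\mathcal E(x)|\le1/\kappa$, and Hoeffding's lemma gives
\[
\mathbb E\,e^{\xi\mathcal E(x)}\le\exp\bigl(|\xi|/\kappa+\xi^2l/8\kappa^2\bigr).
\]
Expanding the square and using Jensen's inequality, we get $\mathbb E(D^{-\mathcal E(x)}-1)^2\lesssim l/\kappa^2$ when $l\le\kappa^2$.

The vector $F_{\hat\gamma}(\tau)$ is the normalisation of $D^{-\mathcal E}F_\gamma(\tau)$. Normalising at most doubles the distance to a unit vector. So
\[
\mathbb E|F_{\hat\gamma}(\tau)-F_\gamma(\tau)|^2\lesssim l(\tau)/\kappa^2,
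\]
and this holds trivially when $l>\kappa^2$. The average of $l(\tau)$ over $J$ is $O(\kappa)$. So for some choice of the $\tau_I$ the mean square error on $J$ is $O(1/\kappa)$. Apply Lemma \ref{lem:pattern} with $m=1$ and $v=w$.
\end{proof}

\begin{lemma}\label{lem:net}
Fix $m\ge1$, $\lambda>0$ and $0<\zeta<1$. Consider an invariant family of wells $\dev_c+b(c)$, where $0<b(c)<1$ and each $c$ is an $m$-pattern with $|J|\le\lambda$ and $V(y)\le100$. There are a net $\mu$ of wells from the family and a number $h\lesssim\lambda+\kappa+\log(m/\zeta)$ such that, for all $f$,
\[
\mu\{u:u(f)<\tfrac1{100}\}\le e^h,\qquad\mu\{u:u(f)<u'(f)+\zeta\}\ge e^{-h}.
\]
Here $u'$ is any member of the family with $u'(f)<\frac1{100}$.
\end{lemma}

\begin{proof}
Put $N=100\max(\lambda,\kappa)$. Round $J$ outwards to integer endpoints, and enlarge it by $\kappa$ on each side. The function $y$ depends on $\gamma$ only through its restriction to this interval.

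By \eqref{eq:complexity}, that restriction is determined, up to $G$ and integer translation, by a binary forest with at most $N$ leaves and a list of at most $N$ group elements of total length at most $N$. This leaves $e^{O(N)}$ possibilities. For each there are $e^{O(N)}$ possibilities for $v$ and $w$. The action of $\R$ removes $t_0$.

There remain the endpoints of $J$ and the number $b(c)$. The vectors $z_0,z_1$ are $O(N)$-Lipschitz in the endpoints. So there are $e^{O(N)}\zeta^{-3}$ members of the family with the following property: every $u'$ is within $\zeta/2$ of a translate of one of them, on the set where $u'<1$. Let $\mu$ be the net that they generate.

Each $z_i$ consists of $m$ pieces per period, with Lipschitz constant $O(mN^2)$. Translating it by a time $t$ therefore moves it by $O(\sqrt{m|t|}+mN^2|t|)$. So the value of the approximating well changes by less than $\zeta/2$ for $t$ in an interval of length $\gtrsim\zeta^2/(mN^2)$. This gives the lower bound.

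For the upper bound, fix a well $u$ of the net. Suppose that $gu$ and $g'u$ are both less than $\frac1{100}$ at $f$. Then $\|gz_0-g'z_0\|<1$, so $|gv^jy(\sigma)-g'v^jy(\sigma)|\le1$ for some $\sigma$ and some $j<m$. Given $g$, \eqref{eq:displace} leaves at most $me^{O(N)}$ choices for $g'$.
\end{proof}

\subsection{Periodic points}
Fix a further parameter $0<\theta\le10^{-5}$. For $s\le100\theta$, define
\[
S(m,\lambda,s)=\{f:\dev_c(f)+\theta V(y)<s\text{ for some $m$-pattern $c$ with }|J|\le\lambda\}.
\]
Only patterns with $V(y)<s/\theta\le100$ can occur here.

\begin{lemma}\label{lem:periodic}
Let $f\in S(m,\lambda,s)$ satisfy $f(t+\frac1{m'})=v'f(t)$, where $m$ divides $m'$. Then $f\in S(m',\lambda m/m',s)$, by means of a pattern whose second entry is $v'$. If $f=P_{m'}f'$, then $f'\in S(1,\lambda m/m',s)$.
\end{lemma}

\begin{proof}
Let $c=(w,v,t_0,y)$ be a pattern witnessing the hypothesis. Cut each of the $m$ segments $v^jy$ into $m'/m$ equal parts. The number $\dev_c(f)+\theta V(y)$ is the average, over the resulting segments $y'$ with their starting times $t'$, of
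\[
\int_0^1|f(t'+2\sigma/m')-y'(\sigma)|^2d\sigma+\theta V(y').
\]
Choose a term that is less than $s$. Then apply Lemma \ref{lem:pattern} to $f$, or to $f'$.
\end{proof}

\subsection{Choices}
Put $s_l=(82-41/l)\theta$ for $l\ge1$. In the next statement we use the same notation for $S(m,\lambda,s)$ and its quotient by $G$.

\begin{proposition}\label{prop:choices}
Let $\eps>0$. One can choose $\theta$, $\kappa$, and open $\T$-subspaces of $\cH/G$ as follows.
\begin{enumerate}[(i)]
\item Subspaces $X_1\subset X_2\subset\cdots$ and $W_r$, with
\[
F(Y'_r)\subset X_r\subset S(1,2r,s_1)\subset W_r.
\]
Both $X_r$ and $W_r$ are $(\eps r+O_\eps(1))$-small. For fixed $r$ and large $p$, neither $X_r^\infi$ nor $W_r^\infi$ has a $C_p$-fixed point.
\item For each prime $p$, subspaces $U_{r,l}$ with
\[
S(p^l,2r/p^l,s_l)\subset U_{r,l}\subset S(p^l,2r/p^l,s_{l+1}).
\]
They are $q_{r,l}$-small, where $q_{r,l}\lesssim l^2\bigl(r/p^l+l\log p+\kappa+\log(1/\theta)\bigr)$.
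\end{enumerate}
\end{proposition}

\begin{proof}
In each case we apply Proposition \ref{prop:small} to nets from Lemma \ref{lem:net}.

For $W_r$, use the wells $\dev_c+\theta V(y)$ of $1$-patterns with $\lambda=2r$. Take $b=\zeta=\theta$, $s=42\theta$ and $s'=\frac1{200}$. The coefficient of $r$ in the dimension bound is $O(1/\log(1/\theta))$, whatever $\kappa$ is. Choose $\theta$ so that it is at most $\eps$.

For $X_r$, let the $r$-th net come from the wells $\dev_c+1/\kappa$ of $1$-patterns with $\lambda=2r$ and $V(y)\le40$. Take $b=\zeta=1/\kappa$ and $s'=\theta$. By Lemma \ref{lem:round}, some $s=O(1/\kappa)$ ensures that $F(Y'_r)\subset X_r$. Proposition \ref{prop:small}(ii) gives $X_r\subset S(1,2r,41\theta)$. The coefficient of $r$ is $O(1/\log(\theta/s))$, which is at most $\eps$ when $\kappa$ is large.

For $U_{r,l}$, use the wells $\dev_c+\theta V(y)$ of $p^l$-patterns with $\lambda=2r/p^l$. Take $b=\theta$, $\zeta=\frac12(s_{l+1}-s_l)$, $s=s_l+\zeta$ and $s'=s_{l+1}$. Then $\log(s'/s)\gtrsim l^{-2}$.
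\end{proof}

This proves Theorem \ref{thm:A}.

\section{Rigidity of tame classes}\label{sec:rigid}

\subsection{Statement}
Let $\cB$ be the quotient by $G$ of the space of pairs $(w,\omega)$, where $w$ has finite order and $\omega\in\ell^1(G)$ is a $w$-invariant probability measure. For fixed $w$ these measures form a convex set on which $Z(w)$ acts properly.

For $f\in H_w\setminus0$, let $\av(f)$ be the long-time average of the measures $|f(t)(\cdot)|^2/\|f\|^2$. This defines a $\T$-invariant rational homology equivalence $\av\colon(\cH/G)^\fin\to\cB$. It commutes with $P_m$ if we set $P_m(w,\omega)=(w^m,\omega)$.

So the part $x^\fin$ of a class $x\in HC^-_n(Y)$ has a rational expansion
\[
\sum_{j\ge0}x_jt^j,\qquad x_j\in\tilde H_{n+2j}(\cB;\Q),
\]
which determines its truncations. By convexity, the expansion does not depend on $\kappa$.

\begin{thm}\label{thm:rigid}
Let $x$ underlie a tame class. Then every truncation of $x^\infi$ is rationally zero. Moreover $x_j=0$ for $j>0$, and $x_0$ is supported on the component $w=1$.
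\end{thm}

Theorem \ref{thm:B} follows. Indeed, $K$-theory commutes with filtered colimits, so we may assume that $G$ is finitely generated. The map $K_n(\bS[G])\to K_n(\Z G)$ is a rational isomorphism \cite{Wald}, compatible with the traces. Now apply Proposition \ref{prop:tame} and take the first truncation.

\subsection{The Frobenius relation}
Fix a tame class. Make the choices of Proposition \ref{prop:choices} for some $\eps\le1/4\ell$. Let
\[
g_r\colon E_r\xrightarrow{\psi}\Sigma^\infty Y_r\simeq\Sigma^\infty Y'_r\xrightarrow{F}\Z[X_r].
\]
There is $r_0$ such that $X_r$ and $X_{r+1}$ are $(2k(r)-2)$-small for all $r\ge r_0$. By Lemma \ref{lem:tame}(ii), $g_r=\xi_r\partial$ for a unique $\xi_r\in HC^-_n(X_r)$, and $\xi_r$ maps to $\xi_{r+1}$.

So all these classes come from the single class $\xi=\xi_{r_0}$. By Lemma \ref{lem:tame}(i), $\xi$ and $F_*x$ have the same truncations in $\cH/G$.

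For a prime $p$, consider also the $\T/C_p$-equivariant map
\[
g'_r\colon E_r\xrightarrow{\psi}\Sigma^\infty Y'_r\xrightarrow{P_pF}\Z[X_{pr}^{C_p}]\to\Z[X_{pr}]^{hC_p}.
\]
Since $\psi$ commutes with $\varphi_p$, its composite to the Tate spectrum is $(g_{pr})^{tC_p}\varphi_p$. Now $g_{pr}=\xi\partial$, and $\partial$ also commutes with $\varphi_p$. So for $r\ge r_0$,
\begin{equation}\label{eq:frob}
g'_r\simeq\xi\partial\qquad\text{as $\T/C_p$-equivariant maps }E_r\to\Z[X_{pr}]^{tC_p}.
\end{equation}
Power maps preserve the splitting into finite and infinite orders, so we may treat the two parts separately. For infinite orders we fix $r$ and let $p$ grow. For finite orders we fix $p$ and let $r$ grow.

\subsection{Elements of infinite order}
Fix $r\ge r_0$ so large that $W=W_r^\infi$ is $q$-small with $q+2\le k(r)$. Let $\eta\in HC^-_n(W)$ be the image of $\xi$. It suffices to show that $\eta$ is rationally zero.

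\begin{lemma}\label{lem:roots}
For all large primes $p$, the map $P_p$ is a homeomorphism from $P_p^{-1}(X_{pr})\subset\cH/G$ onto $X_{pr}^{C_p}$. Moreover $P_p^{-1}(X_{pr})\subset W_r$.
\end{lemma}

\begin{proof}
The inclusion follows from Lemma \ref{lem:periodic}.

Let $f\in H_w$ represent a point of $X_{pr}^{C_p}$. Then $f(t+\frac1p)=vf(t)$ for some $v\in Z(w)$. Lemma \ref{lem:periodic} provides a $p$-pattern for $f$ with $|J|\le2r$. By Lemma \ref{lem:pattern}, the stabiliser $G_f$ then has order $e^{O(r+\kappa)}$. Take $p$ larger than this bound.

Consider the group of pairs $(g,j)\in Z(w)\times\Z$ with $f(t+j/p)=gf(t)$. Its quotient by $(w,p)$ is an extension of $C_p$ by $G_f$. By Sylow's theorems we can choose $v$ with $v^p=w$, and this $v$ is unique up to conjugation by $G_f$. Hence $f=P_pf'$ with $f'\in H_v$, and $f'$ is unique modulo $G$.

Finally, $P_p$ is a closed map. It is an isometric embedding on each $H_v$, and by properness only finitely many of the images come near a given point of $\cH$.
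\end{proof}

By Proposition \ref{prop:choices}(i) and Lemma \ref{lem:loc}(ii), the groups $HP_*(W)$ are finite. So rationally $\eta=\trf(a)$ for a unique $a\in H^\T_{n-1}(W;\Q)$.

Let $p$ be so large that Lemma \ref{lem:roots} holds and that $X_{r_0}^\infi$ and $W$ have no $C_p$-fixed points. Then $\Z[X_{r_0}^\infi]^{tC_p}=0$. So the infinite order part of the right side of \eqref{eq:frob} is null. Lemmas \ref{lem:loc}(i) and \ref{lem:roots} give a map
\[
\Z[X_{pr}^\infi]^{tC_p}\simeq\Z[(X_{pr}^\infi)^{C_p}]^{tC_p}\xrightarrow{P_p^{-1}}\Z[W\langle p\rangle]^{tC_p}.
\]
It takes the left side of \eqref{eq:frob} to $\eta\langle p\rangle\partial$. Here $\eta\langle p\rangle\in HC^-_n(W\langle p\rangle)$ is the restriction of $\eta$ along the $p$-th power map of $\T$.

By Lemma \ref{lem:tame}(iii), $\can\eta\langle p\rangle$ is divisible by $p^{k(r)}$. By Lemma \ref{lem:loc}(ii), it is therefore zero after localising at $p$. Thus $\eta\langle p\rangle=\trf(a')$ for some $a'\in H^\T_{n-1}(W\langle p\rangle;\Z_{(p)})$. Let $\bar a\in H^\T_{n-1}(W;\Z_{(p)})$ be the image of $a'$ under the natural map of Borel constructions.

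Over $\Q$, passing from $W$ to $W\langle p\rangle$ multiplies the rotation operator $B$ of the mixed complex by $p$. Restriction is the isomorphism that substitutes $pt$ for $t$. The transfer applies the rotation operator to the constant term of a cycle. So $\trf(a')$ is the restriction of $p\trf(\bar a)$, and hence $a=p\bar a$.

This holds for all large $p$, and $H^\T_{n-1}(W;\Z)$ is finitely generated. Therefore $a=0$, which proves the first assertion of Theorem \ref{thm:rigid}.

\subsection{Elements of finite order}
Fix a prime $p$, an integer $j\ge0$ and a class $\alpha\in\tilde H^{n+2j}(\cB;\Q)$. For a $\T$-subspace $X\subset\cH/G$, define $\hat\alpha\colon HP_n(X)\to\Q$ as follows. Project to $X^\fin$, apply $\av$, and evaluate $\alpha$ on the coefficient of $t^j$.

The groups $H_*(Z(w);\Z)$ may contain divisible elements. So we need a bound on the denominators of $\hat\alpha$.

\begin{lemma}\label{lem:denominators}
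If $\eps$ is small enough in terms of $p$, $\ell$ and $D$, then
\[
\hat\alpha(HP_n(X_r))\subset p^{-e(r)}\Z_{(p)},\qquad\text{where }e(r)\le r/4p\ell+o(r).
\]
\end{lemma}

\begin{proof}
Fix $l_0\ge1$. Put $l_1=\lceil\log_pr\rceil$, and assume that $l_1\ge l_0$. By Lemma \ref{lem:periodic},
\[
X_r^{C_{p^{l_0}}}\subset U_{r,l_0},\qquad U_{r,l}^{C_{p^{l+1}}}\subset U_{r,l+1}.
\]
Put $m=p^{l_1+1}$ and $U=U_{r,l_1}^{C_m}$. Apply Lemma \ref{lem:loc}(iii) to $X_r,U_{r,l_0},\dots,U_{r,l_1}$ in turn. The exponent of $p$ in the denominators of $\hat\alpha$ on $X_r$ exceeds that on $U$ by at most
\[
l_0^2(\eps r+O_\eps(1))+\sum_{l=l_0}^{l_1}(l+1)^2(q_{r,l}+2)\le\Bigl(l_0^2\eps+O(1)\sum_{l\ge l_0}l^4p^{-l}\Bigr)r+o(r).
\]
Choose $l_0$, and then $\eps$, so that the coefficient of $r$ is at most $1/4p\ell$. It remains to bound the denominators on $U$ independently of $r$.

Let $f\in H_w$ represent a point of $U^\fin$, so that $f(t+\frac1m)=vf(t)$ with $v\in Z(w)$. Lemma \ref{lem:periodic} gives a pattern $(w,v,t_0,y)$ for $f$ with $|J|\le2$. Hence $R(y)\le R_0$, for a constant $R_0$ independent of $r$. Over the time interval $[t_0,t_0+2/m]$, more than half of the mass of $|f|^2$ lies in $B(x_y,R_0)$. The measure $\av(f)$ is an average of translates of this distribution by powers of $v$.

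The element $v^{-m}w$ fixes $f$, so it has finite order. Since $v$ commutes with $w$, it also has finite order. Further, $x_y^{-1}vx_y$ lies in the finite set $B(1,2R_0)$. So all powers of $v$ move $x_y$ by a bounded amount. Thus there is a constant $L$, independent of $r$, such that $\av(f)$ gives mass greater than $\frac12$ to some ball of radius $L$.

Let $\cB_L\subset\cB$ be the subspace defined by this last condition. Straight lines deform it, within $\cB$, to the map replacing $\omega$ by the normalisation of $x\mapsto(\omega(B(x,L))-\frac12)_+$. The new measure is $w$-invariant, and its support has diameter at most $2L$. Modulo $G$, such pairs form a compact polyhedron. So $\alpha$ has bounded denominators on $H_*(\cB_L;\Z)$, as required.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:rigid}]
Take $\eps\le1/4p\ell$ as in Lemma \ref{lem:denominators}. For large $r$, the spectrum $\Z[X_{pr}]^{hC_p}$ has no homotopy above degree $2k(r)-2$. So $g'_r=\xi'\partial$ for some $\xi'\in HC^-_n(X_{pr})$, by Lemma \ref{lem:tame}(ii). By \eqref{eq:frob} and Lemma \ref{lem:tame}(iii), $\can(\xi-\xi')$ is divisible by $p^{k(r)}$ in $HP_n(X_{pr})$.

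We have $\hat\alpha(\can\xi)=\langle\alpha,x_j\rangle$. Once $k(r)>j$, Lemma \ref{lem:tame}(i) gives $\hat\alpha(\can\xi')=p^j\langle\alpha,P_{p*}x_j\rangle$. The factor $p^j$ appears because the generator for $\T/C_p$ pulls back to $pt$. Hence
\[
\langle\alpha,\,x_j-p^jP_{p*}x_j\rangle\in p^{k(r)-e(pr)}\Z_{(p)}.
\]
The exponent is at least $r/4\ell-o(r)$, so the left side is zero.

As $\alpha$ and $p$ were arbitrary, $x_j=m^jP_{m*}x_j$ for every $m\ge1$. The class $x_j$ is supported on finitely many conjugacy classes. Taking $m$ divisible by their orders shows that it is supported at $w=1$. There $P_m$ is the identity, so $x_j=2^jx_j$. Thus $x_j=0$ for $j>0$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $M$ be a connected finite complex and $G=\pi_1M$. Regard $M$ as a subcomplex of $BG$, obtained by attaching cells of dimension at least $3$. The map $H_1(\LL M)\to H_1(\LL BG)$ need not be injective. The following lemma deals with its kernel.

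\begin{lemma}\label{lem:B}
The rotation operator $B\colon H_2(\LL BG,\LL M)\to H_3(\LL BG,\LL M)$ is split injective.
\end{lemma}

\begin{proof}
Work in the component of $w$, and put $\Pi=\pi_2M=\pi_3(BG,M)$. The homotopy fibre of $\LL M\to\LL BG$ is the space of paths in $\widetilde M$ from some point to its $w$-translate. It is connected, with fundamental group $\Pi/(w-1)\Pi$. So $H_2(\LL_wBG,\LL_wM)$ is the group of coinvariants $\Pi_{Z(w)}$.

The class $[\sigma]$ of $\sigma\in\Pi$ is represented by a disc of loops, that is, by a map
\[
(D^2,\partial D^2)\times\T\to(BG,M).
\]
This map is obtained from a constant family of loops in $M$ by taking a boundary connected sum with $\sigma$.

Pull back the universal class in $H^3(BG,M;\Pi)$ by evaluation at time $0$. Cap product with it defines a homomorphism
\[
H_3(\LL_wBG,\LL_wM)\to H_0(\LL_wBG;\Pi)=\Pi_{Z(w)}.
\]
On $B[\sigma]$, it evaluates the universal class on the solid torus above. The result is $\pm[\sigma]$, with a sign independent of $\sigma$.
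\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $y\in K_1(\bS[\Omega M])\cong K_1(\bS[G])\cong K_1(\Z G)$. Its trace lifts to $HC^-_1(\LL M)$. By naturality, the lift maps to the class $x\in HC^-_1(Y)$ of Proposition \ref{prop:tame}. By Theorem \ref{thm:rigid}, the rational truncations of $x$ are determined by $x_0\in H_1(G;\Q)$.

An element $g\in G$ defines a class in $K_1(\Z G)$ that is zero in $Wh(G)$ and has $x_0=\pm[g]$. So after replacing $y$ by a positive multiple and subtracting such a class, we may assume that $x_0=0$.

The second truncation of the trace of $y$ then vanishes rationally in $\LL BG$. It is therefore the boundary of a class $z_0+z_1t$, of degree $2$, in the rational mixed complex of the pair $(\LL BG,\LL M)$ modulo $t^2$. The cycle condition says that $B[z_0]=0$. By Lemma \ref{lem:B}, $[z_0]=0$. The trace of $y$ in $H_1(\LL M;\Q)$ is the boundary of $[z_0]$, so it vanishes.
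\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:C}, the class $\nu=\tr\tau(f)$ has finite order $m$. The right side of \eqref{eq:defect} is additive in $\nu$, so it is killed by $m$ for every $x$. The same formula holds with coefficients in a field; see the remark following \cite[Theorem A]{NSa}. If $m$ is invertible in the field, then the image of $\nu$ is zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cobracket}]
The cobracket is the composite of the transfer $H^\T_*(\LL M,M)\to H_{*+1}(\LL M,M)$, the coproduct, and the projection to Borel homology in both factors. The first and last maps are natural for all continuous maps. The rational coproduct is preserved by Theorem \ref{thm:main}.
\end{proof}

\makeatletter
\def\@currentlabel{3.1}\label{e q:dummy}
\makeatother

\end{document}
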